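# How many regressors can quantile regression inference tolerate?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider linear quantile regression with $n$ observations, $p$ sub-Gaussian regressors, no sparsity, and a conditional error density of Hölder smoothness $s\ge1$. For $p\le n^{1-\alpha}$ we show that the minimax error for any linear contrast of the coefficients has exact order
$$n^{-1/2}+\Big(\frac{p}{n\log n}\Big)^{(s+1)/2}.$$
An estimator with the classical normal limit exists if and only if $p=o(n^{s/(s+1)}\log n)$. One explicit estimator, a smoothed Newton iteration with complex weights, attains the rate for every $s$. We also show that the ordinary Koenker–Bassett estimator and its multiplier bootstrap are valid when $p^2/n\to0$, and that this condition for normality is sharp.

## 1. The problem and previous results

We observe $n$ independent copies of $(x,y)$, where $x\in\mathbb R^p$ has first coordinate 1, $p\ge2$, and
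$$y=x^\top\beta+\varepsilon,\qquad \mathbb P(\varepsilon\le0\mid x)=\tau .$$
Fix $\tau\in(0,1)$, $s\ge1$ and positive constants $\upsilon,\underline f,L$. Let $\mathcal P_s$ be the class of laws satisfying the following two conditions.

- **Design.** $\Sigma=\mathbb Exx^\top$ is invertible, and $\mathbb P(|u^\top\Sigma^{-1/2}x|\ge\upsilon t)\le2e^{-t^2/2}$ for all unit vectors $u$ and all $t\ge0$.
- **Errors.** The conditional distribution function $F(\cdot|x)$ of $\varepsilon$ has a density with $f(0|x)\ge\underline f$. For $k=\lceil s\rceil-1$, the derivatives of $f(\cdot|x)$ of orders $0,\dots,k$ are bounded by $L$, and $|f^{(k)}(t|x)-f^{(k)}(t'|x)|\le L|t-t'|^{s-k}$.

Nothing is assumed about how $f$ depends on $x$. The class $\mathcal P_1$ is the model of He, Pan, Tan and Zhou [1], and it contains every $\mathcal P_s$.

Write $\psi(t)=\tau-1\{t<0\}$ and $\rho(t)=t\psi(t)$. The Koenker–Bassett estimator [2] minimises $\sum_i\rho(y_i-x_i^\top b)$. Let $J=\mathbb E[f(0|x)xx^\top]$, and for $a\ne0$ put
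$$|a|_*=\|\Sigma^{-1/2}a\|,\qquad \ell_n(a)=\frac1n\sum_{i=1}^n a^\top J^{-1}x_i\psi(\varepsilon_i),\qquad V_a=\tau(1-\tau)a^\top J^{-1}\Sigma J^{-1}a .$$
Then $V_a\asymp|a|_*^2$, and $\sqrt{n/V_a}\,\ell_n(a)\Rightarrow N(0,1)$ uniformly, by the Berry–Esseen theorem. The basic question is how fast $p$ can grow if an estimator $\hat\theta$ of $a^\top\beta$ is to satisfy
$$\sqrt{n/V_a}\,(\hat\theta-a^\top\beta)\Rightarrow N(0,1).\tag{1}$$

The best results I know for general designs are sufficient conditions.

| Estimator | Previous condition for (1) | This paper |
|---|---|---|
| Koenker–Bassett | $p^3=o(n)$, up to logarithms [3, 4, 5] | $p^2=o(n)$, sharp |
| Convolution-smoothed ("conquer") [6, 1] | $p^{8/3}=o(n)$ [1] | $p^2=o(n)$ |
| Any estimator | $p^{4\nu/(2\nu-1)}=o(n)$, up to logarithms, with a kernel of order $\nu\ge4$ and a correspondingly smooth density [1] | if and only if $p=o(n^{s/(s+1)}\log n)$ |

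All these earlier conditions stop short of $p=\sqrt n$, however smooth the density is. I know of no earlier impossibility theorem for this problem.

Several neighbouring problems are better understood.

- Weaker growth conditions and bias corrections are known for designs with local or block structure, such as splines [7] and fixed-effects panels [8, 9].
- The coverage bias of quantile regression with $p$ proportional to $n$ is studied in [10, 11].
- For three times differentiable estimating equations, Lin et al. [12] identify a barrier at $p=\sqrt n$ and reach about $n^{2/3}$ with the jackknife.
- For a known functional of smoothness $m$, the rate $n^{-1/2}+(p/n)^{m/2}$ is established in [13, 14].

The last two theories do not apply here, because the score is discontinuous and the nonlinearity $F(\cdot|x)$ is unknown.

## 2. Results

Fix $\alpha\in(0,1)$. Except in Corollary 3, assume $p\le n^{1-\alpha}$. Put
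$$q=p+\log n,\qquad \sigma=\sqrt{q/n},\qquad B_n=\Big(\frac p{n\log n}\Big)^{(s+1)/2}.$$

### The estimator

Let $\widehat K$ be a real, even, $C^\infty$ function, supported in $[-1,1]$ and equal to 1 near 0. Define the entire functions
$$K(\zeta)=\frac1{2\pi}\int\widehat K(\xi)e^{\mathrm i\xi\zeta}\,d\xi,\qquad \psi_h(\zeta)=\tau-\frac12+\int_0^{\zeta/h}K(v)\,dv .$$
Take $h=A\sigma/\sqrt{\log n}$ for a constant $A$, and $N=\lceil4/\alpha\rceil$. Form disjoint folds $\mathcal I_{-1},\mathcal I_0,\dots,\mathcal I_N$, each of size $2m$, where $m=\lfloor n/(2N+4)\rfloor$. In each fold give half the observations the weight $w_j=1+\mathrm i$ and the other half $w_j=1-\mathrm i$.

1. Let $b_0$ be a Koenker–Bassett estimator computed on $\mathcal I_{-1}$.
2. Let $\displaystyle\hat J=\frac1{4m\sqrt\sigma}\sum_{j\in\mathcal I_0}1\{|y_j-x_j^\top b_0|\le\sqrt\sigma\}\,x_jx_j^\top$.
3. For $k=1,\dots,N$, set
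$$b_k=b_{k-1}+\hat J^{-1}\frac1{2m}\sum_{j\in\mathcal I_k}w_j\,x_j\,\psi_h(y_j-x_j^\top b_{k-1})\ \in\mathbb C^p .$$
4. Let $\tilde\beta$ be the average of $\operatorname{Re}b_N$ over the $N+2$ cyclic shifts of the folds. (Set $\tilde\beta=0$ if some $\hat J$ is singular.)

The weights have mean one and their squares have mean zero. As a result, holomorphic functions of the iterates have no second-order bias.

**Theorem 1 (upper bound).** For every sufficiently large constant $A$, which can be chosen independently of $s$,
$$\frac{a^\top(\tilde\beta-\beta)-\ell_n(a)}{|a|_*}=O_P\big(B_n+n^{-1/2-\alpha/32}\big)$$
uniformly over $\mathcal P_s$ and deterministic $a\ne0$. Replacing $J$ and $\Sigma$ in $V_a$ by $\hat J$ and $n^{-1}\sum_ix_ix_i^\top$ gives a ratio-consistent variance estimator.

**Theorem 2 (lower bound).** Suppose $\upsilon\ge2$, $\underline f$ is small enough and $L$ is large enough, in terms of $\tau$ and $s$ only. There is $c>0$ such that, for every sequence of nonzero vectors $a$,
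$$\liminf_{n\to\infty}\ \inf_{\hat\theta}\ \sup_{\mathcal P_s}\ \mathbb P\Big(|\hat\theta-a^\top\beta|\ge c\,|a|_*\,(n^{-1/2}+B_n)\Big)\ge\frac14 .$$

The proof shows that this holds even for the coefficient of a randomised binary treatment, with independent standard Gaussian controls.

**Corollary 3 (exact threshold).** Take the class constants as in Theorem 2, and any sequences $p\ge2$ and $a\ne0$.

- An estimator with error $O_P(|a|_*n^{-1/2})$ uniformly over $\mathcal P_s$ exists if and only if $p=O(n^{s/(s+1)}\log n)$.
- An estimator satisfying (1) uniformly over $\mathcal P_s$ exists if and only if $p=o(n^{s/(s+1)}\log n)$.

### The standard estimators

Let $U$ have a symmetric, bounded, Lipschitz density and finite variance. For $h\ge0$, let $\hat\beta_h$ be any minimiser of $\sum_i\mathbb E_U\,\rho(y_i-x_i^\top b-hU)$. This is the Koenker–Bassett estimator when $h=0$ and conquer when $h>0$.

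**Theorem 4.**

(a) Let $h=0$, or let $C_0\sigma\le h=o(1)$ for a large constant $C_0$. Uniformly over $\mathcal P_1$ and deterministic $a\ne0$,
$$\frac{a^\top(\hat\beta_h-\beta)-\ell_n(a)}{|a|_*}=O_P\Big(\frac qn+h^2+\sqrt{\frac{\sigma+h}n}\Big).$$

(b) If also $p^2/n\to0$ and $nh^4\to0$, then $a^\top\hat\beta_h$ satisfies (1). The multiplier bootstrap with weights uniform on $\{0,2\}$ estimates its distribution consistently.

(c) There is a fixed error density with bounded derivatives of all orders such that the following holds. With errors independent of standard Gaussian covariates, (1) fails for the Koenker–Bassett intercept whenever $\liminf p^2/n>0$.

In [1], the improvement from $p^3$ to $p^{8/3}$ was attributed to smoothing. Theorem 4 shows that the unsmoothed estimator already reaches $p=o(\sqrt n)$. By Corollary 3, no method can gain more than a further factor $\log n$ in that model.

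The results are asymptotic and the constants are not optimised. I make no claim about the finite-sample performance of $\tilde\beta$.

**Sources of ideas.** Imaginary noise was used to cancel Gaussian measurement error by Stefanski and by Novick and Stefanski [15]. Here it cancels non-Gaussian sampling error of unknown covariance. Logarithmic gains like the one in $B_n$ are familiar from nonsmooth functional estimation [16]. The lower bound resembles the collision argument in the leftover hash lemma. Section 6 uses the finite-sample description of regression quantiles in [2], the link between dual variables and leave-one-out signs in [11], and a leave-two-out covariance argument in the style of [17].

## 3. Preliminaries

The constants $c,C$ depend only on the fixed parameters, and $n$ is large. "With high probability" (w.h.p.) means with failure probability $O(n^{-D})$, where $D$ is any fixed number and the constants may depend on $D$.

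In Sections 4 and 6, equivariance lets us assume $\beta=0$, $\Sigma=I$ and $\|a\|=1$. We write $z_i=a^\top J^{-1}x_i$, which is sub-Gaussian. We use three standard facts; see [18] for the tools named.

**(F1)** W.h.p. $\max_i\|x_i\|\le C\sqrt q$. For a fixed function $g$ with values in $[0,1]$, w.h.p.
$$\Big\|\frac1n\sum_i g(x_i,\varepsilon_i)x_ix_i^\top-\mathbb E[g\,xx^\top]\Big\|\le C\sigma .$$
Both follow from Bernstein's inequality on a net of the sphere.

**(F2)** W.h.p. every Koenker–Bassett minimiser has norm at most $C\sigma$.

Indeed, the mean of $\rho(\varepsilon-x^\top b)-\rho(\varepsilon)$ is at least $\underline f\|b\|^2/2-C\|b\|^3$. By symmetrisation and contraction, its sample average is w.h.p. within $Cr\sigma$ of the mean, uniformly over $\|b\|\le r$. Take $r$ to be a large multiple of $\sigma$ and use convexity.

**(F3)** W.h.p. the empirical frequencies of all half-spaces of $\mathbb R^p$ are within $C\sigma$ of their probabilities. For fixed points $v_1,\dots,v_n$ and independent Bernoulli($\pi$) variables $\iota_i$, w.h.p.
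$$\sup_{\text{half-spaces }S}\Big|\sum_{i:\,v_i\in S}(\iota_i-\pi)\Big|\le C(\sqrt{n\pi q}+q).$$
For the second statement, symmetrisation and the VC entropy bound show that the supremum has mean at most $C\,\mathbb E(p\sum_i\iota_i)^{1/2}$. Talagrand's inequality gives the tail.

## 4. Proof of Theorem 1

Throughout this section, $\top$ denotes transpose without conjugation.

**Lemma 5.** Let $W_1,\dots,W_m$ be i.i.d. in $\mathbb C^p$, with
$$\mathbb EW=0,\qquad \mathbb EWW^\top=0,\qquad \|u^\top W\|_{L^4}\le M/m\quad\text{for all unit }u\in\mathbb C^p .$$
Put $S_j=W_1+\dots+W_j$. Let $R\ge2M\sqrt{q/m}$ and $\mathcal E=\{\max_j\|S_j\|\le R\}$. Then $\mathbb P(\mathcal E^c)\le C(1/m+1/q)$. If $G:\mathbb C^p\to\mathbb C$ is entire and $\lambda$-Lipschitz on the ball of radius $5R$ about 0, then
$$\mathbb E\big[|G(S_m)-G(0)|\,1_{\mathcal E}\big]\le C\lambda(M+R)/\sqrt m .$$

*Proof.* The moment assumption gives
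$$\mathbb E\|W\|^2\le\frac{pM^2}{m^2},\qquad \mathbb E\|W\|^4\le\frac{p^2M^4}{m^4}\le\frac{R^4}{m^2},\qquad \mathbb E|\langle W_1,W_2\rangle|^2\le\frac{pM^4}{m^4}.$$
The process $\|S_j\|^2-j\,\mathbb E\|W\|^2$ is a martingale. Its terminal variance is at most
$$m\,\mathbb E\|W\|^4+2m^2\,\mathbb E|\langle W_1,W_2\rangle|^2\le R^4(1/m+1/q).$$
Since $m\,\mathbb E\|W\|^2\le R^2/4$, Doob's inequality gives the first claim.

Let $\|S\|\le R$. By Cauchy's estimates, the degree-$k$ Taylor term $G_k(S;w)$ of $G$ at $S$ satisfies
$$|G_k(S;w)|\le4R\lambda\,(\|w\|/4R)^k\qquad(k\ge1).$$
Because $\mathbb EW=0$ and $\mathbb EWW^\top=0$, the variables
$$1\{\|S_{j-1}\|\le R\}\,\big(G_1(S_{j-1};W_j)+G_2(S_{j-1};W_j)\big)$$
are martingale differences. The linear term has second moment at most $\lambda^2M^2/m^2$. So their sum has second moment at most
$$Cm\lambda^2\big(M^2/m^2+\mathbb E\|W\|^4/R^2\big)\le C\lambda^2(M^2+R^2)/m .$$
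On $\mathcal E$ we have $\|W_j\|\le2R$, so this sum differs from $G(S_m)-G(0)$ by at most $C\lambda R^{-2}\sum_j\|W_j\|^3$. The last expression has mean at most $C\lambda R/\sqrt m$. ∎

**Step 1: the pilots.** By (F2), $\|b_0\|\le C\sigma$ w.h.p. Given $b_0$, the bias of $\hat J$ is at most $C(\sqrt\sigma+\|b_0\|)$, because $f$ is Lipschitz. By (F1), its fluctuation is at most $C\sigma/\sqrt\sigma$. Hence w.h.p.
$$\|b_0\|\le C\sigma,\qquad\|\hat J-J\|\le C\sqrt\sigma,\qquad\|\hat J^{-1}\|\le2/\underline f .\tag{2}$$
Together with (F1), this proves the claim about the variance estimator.

From now on we condition on the two pilot folds and assume (2). Set $R=\Lambda\sigma$, where the constant $\Lambda$ is fixed in Step 3. It is large enough that $\|b_0\|\le R$.

**Step 2: the population iteration contracts on a complex ball.** Write $K_h=h^{-1}K(\cdot/h)$. Integration by parts gives
$$|K(t+\mathrm iu)|\le C_j(1+|t|)^{-j}e^{|u|}\quad\text{for every }j.$$
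Also $\int K(t+\mathrm iu)\,dt=1$ for all $u$, and $\int t^jK(t)\,dt=0$ for $j\ge1$. Shifting contours gives
$$\psi_h(t+\mathrm iu)=\tau-\int_t^\infty K_h(v+\mathrm iu)\,dv=\tau-1+\int_{-\infty}^tK_h(v+\mathrm iu)\,dv .$$
It follows that $|\psi_h(t+\mathrm iu)-\psi(t)|\le C(1+|t|/h)^{-2}e^{|u|/h}$.

Let $b\in\mathbb C^p$ with $\|b\|\le6R$. Put $\zeta=x^\top b$ and $Y=he^{9|\zeta|/h}$. Since $f$ is bounded and Lipschitz,
$$\mathbb E\big[|\psi_h(\varepsilon-\zeta)-\psi(\varepsilon)|^8\mid x\big]\le C\big(he^{8|\zeta|/h}+|\zeta|\big)\le CY,$$
$$\big|\mathbb E[K_h(\varepsilon-\zeta)\mid x]-f(0|x)\big|\le L\int|K_h(t-\zeta)|\,|t|\,dt\le C(h+|\zeta|)e^{|\zeta|/h}\le CY .$$
Sub-Gaussianity gives, with an absolute constant $C'$,
$$\|Y\|_{L^2}\le Che^{C'\upsilon^2R^2/h^2}=Ch\,n^{C'\upsilon^2\Lambda^2/A^2}.$$
Choose $A$ so that $C'\upsilon^2\Lambda^2/A^2\le\alpha/5$. Since $h\le\sigma\le Cn^{-\alpha/2}$, we get $\|Y\|_{L^2}\le\sqrt\sigma$. Therefore
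$$\|\psi_h(\varepsilon-x^\top b)-\psi(\varepsilon)\|_{L^8}\le C\sigma^{1/16},\qquad\big\|\mathbb E[K_h(\varepsilon-x^\top b)xx^\top]-J\big\|\le C\sqrt\sigma .\tag{3}$$

Define
$$\Psi(b)=\mathbb E[x\,\psi_h(\varepsilon-x^\top b)],\qquad T(b)=b+\hat J^{-1}\Psi(b).$$
These maps are entire, by dominated convergence. The derivative of $T$ is $I-\hat J^{-1}\mathbb E[K_h(\varepsilon-x^\top b)xx^\top]$. By (2) and (3), $T$ is $\lambda$-Lipschitz on the ball of radius $6R$, with $\lambda=C\sqrt\sigma$.

Taylor's theorem and the vanishing moments of $K$ give
$$|\mathbb E[\psi_h(\varepsilon)\mid x]|=\Big|\tau-\int K(u)F(hu|x)\,du\Big|\le Ch^{s+1}.$$
So $\|T(0)\|\le Ch^{s+1}$, and $T$ maps the ball of radius $6R$ into the ball of radius $R$. Since $\lambda^N\le C/n$,
$$\|T^N(b_0)\|\le\lambda^NR+2\|T(0)\|\le C(B_n+n^{-1}).\tag{4}$$

**Step 3: the noise from the first $N-1$ iterations is negligible.** We have $b_k=T(b_{k-1})+S^{(k)}$, where
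$$S^{(k)}=\frac1{2m}\sum_{j\in\mathcal I_k}w_jX_j,\qquad X_j=\hat J^{-1}\big(x_j\psi_h(\varepsilon_j-x_j^\top b_{k-1})-\Psi(b_{k-1})\big).$$
Condition on the earlier folds, and suppose $\|b_{k-1}\|\le2R$. Pair observations with conjugate weights. Then $S^{(k)}$ is a sum of $m$ independent copies of
$$W=\frac{(1+\mathrm i)X+(1-\mathrm i)X'}{2m},$$
where $X,X'$ are i.i.d. and centred. Since $(1+\mathrm i)^2+(1-\mathrm i)^2=0$, we have $\mathbb EWW^\top=0$.

By (3), $\|\psi_h(\varepsilon-x^\top b_{k-1})\|_{L^8}\le2$ for large $n$. By Hölder's inequality, the moment condition of Lemma 5 then holds with a constant $M$ depending only on $\upsilon$ and $\underline f$. In particular, $M$ does not depend on $\Lambda$ or $A$. We may therefore fix $\Lambda$ first, so that $R\ge2M\sqrt{q/m}$, and then fix $A$ as in Step 2.

By Lemma 5 and induction, $\|b_k\|\le2R$ for all $k\le N$ with probability tending to one. Now telescope:
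$$a^\top b_N=a^\top T^N(b_0)+\sum_{k=1}^{N-1}\big(G^{(k)}(S^{(k)})-G^{(k)}(0)\big)+a^\top S^{(N)},\tag{5}$$
where $G^{(k)}(w)=a^\top T^{N-k}\big(T(b_{k-1})+w\big)$. For $k<N$, this function is determined by the earlier folds, is entire, and is $\lambda$-Lipschitz on $\|w\|\le5R$. By Lemma 5, the sum in (5) is $O_P(\sqrt{\sigma/n})$.

**Step 4: the last iteration.** The difference
$$a^\top S^{(N)}-\frac1{2m}\sum_{j\in\mathcal I_N}w_jz_j\psi(\varepsilon_j)$$
is conditionally an average of independent centred variables. By (2) and (3), their $L^2$ norms are at most $C\sigma^{1/16}$. Since $\operatorname{Re}w_j=1$, (4) and (5) give
$$a^\top\operatorname{Re}b_N=\frac1{2m}\sum_{j\in\mathcal I_N}z_j\psi(\varepsilon_j)+O_P\big(B_n+n^{-1/2}\sigma^{1/16}\big).$$
Average over the cyclic shifts. Each fold comes last once, and only $O(1)$ observations are unused. So the leading terms average to $\ell_n(a)+O_P(1/n)$. ∎

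## 5. Proofs of Theorem 2 and Corollary 3

We hide a rapid oscillation in the error density. It moves the quantile, but the remaining uncertainty about the nuisance coefficients makes it undetectable.

Let $f_0$ be the normal density with variance 1 and $\tau$-quantile 0. Call $f=f_0+\Delta$ *admissible* if $\Delta$ is smooth and supported in $[-1,1]$, with
$$\int\Delta=0,\qquad|\Delta|\le f_0/2,\qquad\int(\Delta')^2\le1 .$$

**Lemma 6.** There is $c_*>0$, depending only on $\tau$, with the following property. Let $r=\sqrt{d/n}$ be sufficiently small, and let $\gamma$ be uniform on the ball of radius $r$ in $\mathbb R^d$. Observe at most $n$ pairs $(g_i,\ g_i^\top\gamma+e_i)$. Here $g_i\sim N(0,I_d)$, the $e_i$ have admissible and possibly different densities, and $\gamma$, the $g_i$ and the $e_i$ are independent. Then every estimator $\hat\gamma$, possibly randomised, satisfies
$$\mathbb P(\|\hat\gamma-\gamma\|\le c_*r)\le e^{-d}.$$

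*Proof.* For admissible $f$,
$$\int\frac{(f(u-t)-f(u))^2}{f(u)}\,du\le2t^2\sup_{|v|\le|t|}\int\frac{f'(u)^2}{f_0(u+v)}\,du\le Ct^2e^{Ct^2}.$$
Hence $\int f(u-t)^2/f(u)\,du\le e^{C_*t^2}$, where $C_*$ depends only on $\tau$.

Compare with the experiment in which $\gamma$ has the same prior but the responses are just $e_i$. The likelihood ratio has second moment at most $(1-2C_*r^2)^{-n/2}\le e^{2C_*d}$. In the comparison experiment $\hat\gamma$ is independent of $\gamma$, so the event has probability at most $c_*^d$ by a volume bound. By Cauchy–Schwarz, its true probability is at most $(e^{2C_*}c_*)^{d/2}$. Take $c_*=e^{-2C_*-2}$. ∎

**The design.** Rotate the non-intercept coordinates so that $a=(a_1,a_2,0,\dots,0)$ with $a_1a_2\ge0$. Take $x=(1,\omega,g)$, where $\omega$ is a uniform sign, $g\sim N(0,I_d)$ is independent of $\omega$, and $d=p-2$. Then $\Sigma=I$, and the design condition holds with $\upsilon=2$.

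With error density $f_0$, the parameters $\beta=0$ and $\beta=a/(\|a\|\sqrt n)$ give Kullback–Leibler divergence $1/2$. Their total variation distance is therefore at most $1/2$, which proves the $n^{-1/2}$ part of the theorem. For the $B_n$ part we may assume $p\ge n^{1/4}$, since otherwise $B_n=o(n^{-1/2})$.

**The perturbation.** Fix $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$. For a small constant $\kappa>0$, put
$$h=\frac{c_*r}{7\sqrt{\log n}},\qquad\Delta(t)=\frac d{dt}\Big(\kappa h^{s+1}\chi(t)\cos(t/h)\Big).$$
Then $\|\Delta^{(j)}\|_\infty\le C_j\kappa h^{s-j}$. For $k=\lceil s\rceil-1$ this gives
$$|\Delta^{(k)}(t)-\Delta^{(k)}(t')|\le C\kappa h^{s-k}\min(1,|t-t'|/h)\le C\kappa|t-t'|^{s-k}.$$
So $f_1=f_0+\Delta$ has the required smoothness. It is admissible because $s\ge1$. Its distribution function at 0 equals $\tau+\kappa h^{s+1}$, so its $\tau$-quantile $\theta$ satisfies $|\theta|\asymp h^{s+1}\asymp B_n$.

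Draw $\gamma$ as in Lemma 6 and let $y=g^\top\gamma+e$. We compare two hypotheses.

- Under $H_0$, the error $e$ has density $f_0$. Then $\beta=(0,0,\gamma)$.
- Under $H_1$, it has density $f_1$ when $\omega=1$ and $f_0$ when $\omega=-1$. Then $\beta=(\theta/2,\theta/2,\gamma)$.

Both hypotheses are mixtures of laws in $\mathcal P_s$. The target $a^\top\beta$ is constant under each, and the two values differ by at least $|\theta|\|a\|/2$. It suffices to prove that the two laws of the data satisfy
$$\mathrm{TV}(H_0,H_1)\le C/n.\tag{6}$$

**Proof of (6).** Condition on $\omega_1,\dots,\omega_n$. Pass from $H_0$ to $H_1$ by changing the error density of one observation at a time. Consider the step that changes observation $k$.

The joint law of $\gamma$, $g_k$ and the other observations is the same before and after this step. Let $\nu$ be the conditional law of $g_k^\top\gamma$ given $g_k$ and the other observations. The two conditional densities of $y_k$ differ by $\Delta*\nu$. So the step costs $\frac12\mathbb E\|\Delta*\nu\|_1$ in total variation.

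Let $\gamma'$ be an independent draw from the posterior of $\gamma$ given the other observations. It is a randomised estimator of $\gamma$, and $g_k$ is independent of $(\gamma,\gamma')$. Lemma 6 therefore bounds the Fourier transform of $\nu$:
$$\mathbb E|\hat\nu(\xi)|^2=\mathbb Ee^{\mathrm i\xi g_k^\top(\gamma-\gamma')}=\mathbb Ee^{-\xi^2\|\gamma-\gamma'\|^2/2}\le e^{-d}+e^{-\xi^2c_*^2r^2/2}.$$
For $|\xi|\ge1/(2h)$, this is at most $2n^{-6}$.

For the low frequencies, use
$$|\hat\Delta(\xi)|\le\kappa h^{s+1}|\xi|\,\big(|\hat\chi(\xi-1/h)|+|\hat\chi(\xi+1/h)|\big).$$
Since $\hat\chi$ decays faster than every power and $h\le n^{-\alpha/2}$, we have $\int_{|\xi|\le1/(2h)}|\hat\Delta|^2\le n^{-6}$. Plancherel's theorem and $\|\Delta\|_2\le C$ now give $\mathbb E\|\Delta*\nu\|_2^2\le Cn^{-6}$.

Splitting the $L^1$ norm at $|t|=n$ gives
$$\mathbb E\|\Delta*\nu\|_1\le\sqrt{2n}\;\mathbb E\|\Delta*\nu\|_2+\|\Delta\|_1\,\mathbb P(|g_k^\top\gamma|>n-1)\le Cn^{-2}.$$
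Summing over at most $n$ steps proves (6), and hence Theorem 2. ∎

**Proof of Corollary 3.** Fix $\alpha<1/(s+1)$. Note that
$$\sqrt n\,B_n=\Big(\frac{p}{n^{s/(s+1)}\log n}\Big)^{(s+1)/2}.$$
Both sufficiency claims follow from Theorem 1.

For necessity we may assume $p\le n^{1-\alpha}$. For larger $p$, run the construction on $\lfloor n^{1-\alpha}\rfloor$ coordinates and add independent Gaussian regressors with zero coefficients. The first claim then follows from Theorem 2.

For the second, suppose $\sqrt nB_n$ is bounded away from zero along a subsequence. Uniform validity of (1) would make $\mathbb P(\hat\theta\le0)$ tend to $1/2$ under $H_0$ and stay away from $1/2$ under $H_1$. This contradicts (6). ∎

## 6. Proof of Theorem 4

In this section $\psi_h(t)=\mathbb E_U\psi(t-hU)$, so $\psi_0=\psi$. Write $\hat b$ for the estimator, and $\hat b_{-i}$, $\hat b_{-ij}$ for its versions with one or two observations removed.

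We first establish three properties, with $\eta=C_1q/n$ for a large constant $C_1$.

- **(P1)** W.h.p. all these estimators have norm at most $C(\sigma+h)$.
- **(P2)** W.h.p. $\|\hat b-\hat b_{-i}\|\le\eta$ and $\|\hat b_{-i}-\hat b_{-ij}\|\le\eta$ for all $i\ne j$.
- **(P3)** $\sum_iz_i\psi_h(\varepsilon_i-x_i^\top\hat b_{-i})=O_P(q)$.

### 6.1 The unsmoothed estimator

Property (P1) is (F2). Let $Q(b)=\sum_i\rho(\varepsilon_i-x_i^\top b)$. Take $\hat b$ to be its lexicographically smallest minimiser. If the design matrix $\mathbf X$ is rank deficient, which w.h.p. does not happen, put $\hat b=0$. Lemma 7 shows that w.h.p. every other minimiser is within $\eta$ of $\hat b$, so this choice loses nothing.

Put $r_i=\varepsilon_i-x_i^\top\hat b$ and $H=\{i:r_i=0\}$. For a full-rank design, the vectors $(x_i)_{i\in H}$ span $\mathbb R^p$. Otherwise $Q$ would be constant on a segment having $\hat b$ in its interior. The errors are continuous given $\mathbf X$, so almost surely $|H|=p$ and $\hat b=\mathbf X_H^{-1}\varepsilon_H$.

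By the Paley–Zygmund inequality, there is $c_1>0$ such that
$$\mathbb P\big(\operatorname{sgn}(\varepsilon)\,x^\top u\ge1/2\big)\ge4c_1\quad\text{for all unit }u.$$
Set $t_0=\min(\underline f,\tau,1-\tau,c_1)/(4L)$.

**Lemma 7.** If $C_1$ is large, then w.h.p. $Q(\hat b+\delta)-Q(\hat b)\ge q\|\delta\|$ whenever $\|\delta\|\ge\eta$.

*Proof.* We have the exact identity
$$Q(\hat b+\delta)-Q(\hat b)=Q'(\hat b;\delta)+\sum_{i\notin H}\big(\operatorname{sgn}(r_i)x_i^\top\delta-|r_i|\big)_+,\tag{7}$$
where
$$Q'(\hat b;\delta)=\sum_{i\in H}\rho(-x_i^\top\delta)-\sum_{i\notin H}\psi(r_i)x_i^\top\delta\ \ge0$$
is the directional derivative.

A candidate $\mathbf X_{H}^{-1}\varepsilon_{H}$ is the selected minimiser exactly when this derivative is nonnegative in all directions and positive in all lexicographically negative directions. That condition involves only $\mathbf X$, $H$ and the signs of the other residuals. Let $\mathcal G$ be generated by $\mathbf X$, $H$, $\hat b$ and those signs. It follows that, given $\mathcal G$, the errors $(\varepsilon_i)_{i\notin H}$ are independent. Each has the density $f(\cdot|x_i)$, conditioned on the appropriate side of $x_i^\top\hat b$.

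For a unit vector $u$, define the $\mathcal G$-measurable set
$$I_u=\{i\notin H:\ |x_i^\top\hat b|\le t_0,\ \operatorname{sgn}(r_i)x_i^\top u\ge1/2\}.$$
By (F1)–(F3), the following hold w.h.p.

- For every $u$, at least $3c_1n$ indices satisfy $\operatorname{sgn}(\varepsilon_i)x_i^\top u\ge1/2$.
- At most $c_1n$ indices satisfy $|\varepsilon_i|\le t_0$.
- At most $t_0^{-2}\sum_i(x_i^\top\hat b)^2\le Cq\le c_1n$ indices satisfy $|x_i^\top\hat b|>t_0$.

Outside the last two groups, $r_i$ is nonzero and has the sign of $\varepsilon_i$. So w.h.p. $|I_u|\ge c_1n$ for all $u$, and this event is $\mathcal G$-measurable.

Now condition on $\mathcal G$. Consider the indices $i\notin H$ with $|x_i^\top\hat b|\le t_0$. For these, the events $\{|r_i|\le\eta/4\}$ are independent, with probabilities at least $\pi=\underline f\eta/8$. Their indicators therefore dominate independent Bernoulli($\pi$) variables. Since $n\pi=C_1\underline fq/8$, (F3) shows that for large $C_1$, w.h.p. every $I_u$ contains at least $c_1n\pi/2$ indices with $|r_i|\le\eta/4$.

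Each such index contributes at least $\eta/4$ to (7) at $\delta=\eta u$. Thus, for large $C_1$,
$$Q(\hat b+\eta u)-Q(\hat b)\ge c_1n\pi\eta/8\ge q\eta .$$
Convexity extends the bound to $\|\delta\|\ge\eta$. ∎

Apply Lemma 7 to the samples with one or two observations removed. Restoring observation $i$ adds a term with Lipschitz constant at most $\|x_i\|\le C\sqrt q<q$. So the minimiser moves by at most $\eta$, which proves (P2).

For (P3), let $i\notin H$. On the segment from $\hat b$ to $\hat b_{-i}$, the loss without observation $i$ is at most its value at $\hat b$, while $Q$ is at least its value at $\hat b$. Hence $\rho(\varepsilon_i-x_i^\top b)\ge\rho(r_i)>0$ along the segment, and the residual does not change sign.

The optimality condition reads $\sum_ix_i\hat\psi_i=0$, where $\hat\psi_i\in[\tau-1,\tau]$ and $\hat\psi_i=\psi(r_i)$ for $i\notin H$. So when the designs involved have full rank,
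$$\Big|\sum_iz_i\psi(\varepsilon_i-x_i^\top\hat b_{-i})\Big|\le\sum_{i\in H}|z_i|.\tag{8}$$
The next lemma completes (P3).

**Lemma 8.** $\mathbb E\sum_{i\in H}|z_i|\le Cq$.

*Proof.* Put $u_i=x_i^\top\hat b$, and fix all the data except $\varepsilon_i=t$. We claim that $u_i$ is nondecreasing in $t$. Suppose $t<t'$ gave fitted values $u>u'$. By convexity,
$$\rho(t-u')+\rho(t'-u)\le\rho(t-u)+\rho(t'-u').$$
Then both selected minimisers would solve both problems. By the lexicographic rule they would coincide, a contradiction.

Let $\phi$ be the projection onto $[-t_0,t_0]$, and put $g(t)=\phi(u_i)$. This function is nondecreasing, and it equals $t$ on the set $\{t\in[-t_0,t_0]:i\in H\}$. With probabilities and expectations taken over $\varepsilon_i$ only, this gives
$$\mathbb P(i\in H,\ |\varepsilon_i|\le t_0)\le L\,\big(g(t_0)-g(-t_0)\big).$$
By the choice of $t_0$, we also have
$$\mathbb E[\psi(\varepsilon_i)g(\varepsilon_i)]=\mathbb E\big[\psi(\varepsilon_i)(g(\varepsilon_i)-g(0))\big]\ge\frac{\tau(1-\tau)}2\big(g(t_0)-g(-t_0)\big).$$
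If $i\in H$ and $|\varepsilon_i|>t_0$, then $|u_i|>t_0$. Therefore
$$\mathbb E\sum_{i\in H}|z_i|\le C\,\mathbb E\sum_i|z_i|\big(\psi(\varepsilon_i)\phi(u_i)+1\{|u_i|>t_0\}\big).$$

The bracket is bounded, and it is at most $\psi(\varepsilon_i)u_i+Cu_i^2$. W.h.p. we have $\|\hat b\|\le C\sigma$ and $\|\sum_i|z_i|x_ix_i^\top\|\le Cn$. For the latter bound, apply (F1) to the function $\min(|z|/\log n,1)$, and use $\max_i|z_i|\le\log n$ and $\sigma\log n\to0$. Thus
$$\mathbb E\sum_{i\in H}|z_i|\le C\sigma\,\mathbb E\Big\|\sum_i|z_i|\psi(\varepsilon_i)x_i\Big\|+Cn\sigma^2+o(1)\le C\sigma\sqrt{np}+Cq\le Cq .\qquad∎$$

### 6.2 The smoothed estimator

We use the concentration theorem and the uniform Hessian bound of [1, Sections 4.2 and 4.3], with their confidence parameter a multiple of $\log n$. For $C_0\sigma\le h=o(1)$, they give w.h.p.:

- $\|\hat b\|\le C(\sigma+h^2)$;
- on $\|b\|\le r$, the Hessian of the averaged loss is within $C\big(\sqrt{p\log n/(nh)}+r\big)$ of its population value at 0.

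That population value is $J+O(h)$. So (P1) holds, and the summed losses are $cn$-strongly convex on a ball containing all the estimators. Hence $\|\hat b-\hat b_{-i}\|\le C\|x_i\|/n$, and likewise for a second deletion. This gives (P2), and also $|x_i^\top(\hat b-\hat b_{-i})|\le\eta$.

Since $\sum_iz_i\psi_h(\varepsilon_i-x_i^\top\hat b)=0$ and $\psi_h$ is monotone, the sum in (P3) is w.h.p. bounded in absolute value by
$$\sum_i|z_i|\big(\psi_h(\varepsilon_i-x_i^\top\hat b_{-i}+\eta)-\psi_h(\varepsilon_i-x_i^\top\hat b_{-i}-\eta)\big).$$
Integrating over $\varepsilon_i$ shows that this has mean at most $2L\eta\,n\,\mathbb E|z_1|\le Cq$. This proves (P3).

### 6.3 Parts (a) and (b)

Define
$$\mu(b)=\mathbb E[z\,\psi_h(\varepsilon-x^\top b)]=\mathbb E\big[z\,(\tau-F(x^\top b+hU|x))\big].$$
This function is bounded and $C$-Lipschitz, and $\mu(b)=-a^\top b+O(\|b\|^2+h^2)$. Put
$$\xi_i=z_i\big(\psi_h(\varepsilon_i-x_i^\top\hat b_{-i})-\psi(\varepsilon_i)\big)-\mu(\hat b_{-i}).$$
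By (P1) and (P2), w.h.p.
$$a^\top\hat b-\ell_n(a)=\frac1n\sum_i\xi_i-\frac1n\sum_iz_i\psi_h(\varepsilon_i-x_i^\top\hat b_{-i})+O\Big(\frac qn+h^2\Big).\tag{9}$$
In view of (P3), part (a) follows from
$$\mathbb E\Big(\sum_i\xi_i\Big)^2\le Cn(\sigma+h)+Cq^2 .\tag{10}$$

*Diagonal terms.* We have $|\psi_h(\varepsilon-t)-\psi(\varepsilon)|\le\mathbb P_U(|\varepsilon|\le|t|+h|U|)$. With the density bound and (P1), this gives $\mathbb E\xi_i^2\le C(\sigma+h)$.

*Off-diagonal terms.* Let $\xi_{ij}$ be $\xi_i$ with $\hat b_{-i}$ replaced by $\hat b_{-ij}$. Both $\xi_i$ and $\xi_{ij}$ have mean zero over observation $i$, and $\xi_{ij}$ does not involve observation $j$. Hence
$$\mathbb E\xi_i\xi_j=\mathbb E(\xi_i-\xi_{ij})(\xi_j-\xi_{ji}).$$

Condition on the other $n-2$ observations. For $k\in\{i,j\}$ put $e_k=\varepsilon_k-x_k^\top\hat b_{-ij}$. For a measurable function $\delta$ we can write
$$\hat b_{-i}-\hat b_{-ij}=\delta(x_j,e_j),\qquad\hat b_{-j}-\hat b_{-ij}=\delta(x_i,e_i).$$
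Replace $\delta$ by 0 wherever its norm exceeds $\eta$. By (P2), this changes the overall expectation by $O(n^{-2})$.

With independent copies $U_i,U_j$ of $U$, we then have $|\xi_i-\xi_{ij}|\le\mathbb E_{U_i}D_i+C\eta$, where
$$D_i=|z_i|\,1\big\{|e_i-hU_i|\le|x_i^\top\delta(x_j,e_j)|\big\},$$
and symmetrically for $j$. Integrating over $e_i$ gives $\mathbb ED_i\le C\eta$.

Given $x_i$ and $x_j$, the pair $(e_i,e_j)$ has density at most $L^2$. So for fixed $U_i,U_j$,
$$\mathbb ED_iD_j\le L^2\iint\mathbb E\Big[|z_iz_j|\,1\{|t-hU_i|\le|x_i^\top\delta(x_j,t')|\}\,1\{|t'-hU_j|\le|x_j^\top\delta(x_i,t)|\}\Big]\,dt\,dt' .$$
Here $x_i$ is independent of $\delta(x_j,t')$, and $x_j$ is independent of $\delta(x_i,t)$. By Hölder's inequality and the sub-Gaussian tails, the integrand is at most
$$C\exp\Big(-c\,\frac{(t-hU_i)^2+(t'-hU_j)^2}{\eta^2}\Big).$$
Therefore $\mathbb ED_iD_j\le C\eta^2$, and $|\mathbb E\xi_i\xi_j|\le C\eta^2$. This proves (10) and part (a).

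The normal limit in (b) is immediate from (a). For the bootstrap, let the weights be $w_i^\flat\in\{0,2\}$. Given the weights, the bootstrap estimator $\hat\beta_h^\flat$ is the same estimator on an i.i.d. subsample, whose size is $n/2+O_P(\sqrt n)$. Applying (a) to both samples gives
$$a^\top(\hat\beta_h^\flat-\hat\beta_h)=\frac1n\sum_i(w_i^\flat-1)z_i\psi(\varepsilon_i)+o_P(n^{-1/2}).$$
By Markov's inequality, the remainder is also negligible conditionally on the data, in probability. The conditional Lyapunov theorem completes the proof of (b).

### 6.4 Part (c)

Choose $\chi_1\in C_c^\infty(-1,1)$ with $\chi_1'(0)>0$, $\int(\chi_1')^2\le1$, and integral zero on each half-line. For large $l$, the density
$$f(t)=f_0(t)+l^{-1}\chi_1(l^2t)$$
is admissible and has $\tau$-quantile 0. Also $f'(0)\to\infty$ as $l\to\infty$. Since $c_*$ in Lemma 6 depends only on $\tau$, we can fix $l$ so that $f'(0)c_*^2\ge5$.

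Let $x=(1,g)$ with $g\sim N(0,I_{p-1})$, and let $a$ select the intercept. Then $z_i=1/f(0)$.

The minimiser is almost surely unique. Indeed, an edge of minimisers would have a direction $\delta$ orthogonal to $p-1$ of the rows. The remaining rows would satisfy $\sum_ic_ix_i^\top\delta=0$ for some $c_i\in\{\tau,\tau-1\}$. Given the $p-1$ rows, each of these finitely many sums is a nondegenerate Gaussian variable, so this has probability zero.

By equivariance, the law of the estimation error does not depend on the slopes. Lemma 6 therefore gives $\|\hat b\|^2\ge c_*^2(p-1)/n$ with probability tending to one.

Apply (8) to $n+1$ observations and take expectations. Since $|H|=p$, exchangeability gives $|\mathbb EF(x^\top\hat b)-\tau|\le p/n$, where $x$ is independent of $\hat b$. For fixed $b$ with intercept $b_1$,
$$\mathbb EF(x^\top b)=\tau+f(0)b_1+\tfrac12f'(0)\|b\|^2+O(\|b\|^3).$$
Let $\mathcal E$ be the high-probability event on which (P1) and (9) hold. Then, for large $n$,
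$$f(0)\,\mathbb E[\hat b_11_{\mathcal E}]\le\big(1-\tfrac12f'(0)c_*^2+o(1)\big)\frac pn\le-\frac pn.\tag{11}$$

Because $p\ge c\sqrt n$, (8)–(10) show that $(n/p)\hat b_11_{\mathcal E}$ is bounded in $L^2$. If (1) held, then along a subsequence this variable would converge in law to a centred, possibly degenerate, normal variable. By uniform integrability its mean would tend to zero. This contradicts (11). ∎
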